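\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\xx}{\mathfrak x}
\newcommand{\yy}{\mathfrak y}
\newcommand{\zz}{\mathfrak z}
\newcommand{\F}{\mathbb F}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Tp}{\Theta_2^p}
\newcommand{\Stwo}{\mathrm S_2^p}
\newcommand{\CeqP}{\mathrm{C}_{=}\mathrm{P}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\iso}{Iso}

\title{Formula Isomorphism in One Round of NP Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of the Formula Isomorphism (FI) problem up to
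randomized reductions: it is equivalent to the complete problems of
$\Tp=\mathrm P^{\NP}_{\|}$, polynomial time with one round of parallel NP
queries. The best previous upper bounds were $\Sigma_2^p$ for FI and
$\mathrm{BP}\cdot\Sigma_2^p$ for its complement (Agrawal and Thierauf, 1996).
Our upper bound is a zero-error algorithm. It applies to strings given by
circuits under any efficiently computable action of a finite group. We also
place all these problems in $\Stwo\cap\CeqP$, and hence in $\Pi_2^p$.

The algorithm resembles the ``local certificates'' of Babai's graph isomorphism
test. A window into the input is grown until the symmetries seen through it
are symmetries of the whole input. Our strings have exponential length, so the
window cannot be a union of orbits. We move its points by random subproducts
instead, and show that growth must then stop after $O(\log|G|)$ steps, where
$G$ is the acting group.
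\end{abstract}

\section{Introduction}

\subsection{Results and philosophy}

\subsubsection{Results: the Formula Isomorphism problem}

Two Boolean formulas in the same $n$ variables are \emph{isomorphic} if they
compute the same function after the variables of one of them are suitably
permuted. The \emph{Formula Isomorphism (FI) problem} is to decide this
relation. The class $\Tp=\mathrm P^{\NP}_{\|}$ consists of the languages
decidable in polynomial time with one round of parallel queries to an NP
oracle. It lies between $\NP\cup\mathrm{coNP}$ and $\mathrm P^{\NP}$.

Our main result identifies the complexity of FI with that of this class.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item FI has a zero-error randomized polynomial-time algorithm that makes one
round of parallel NP queries.
\item Every language in $\Tp$ reduces to FI by a randomized many-one reduction
with one-sided, exponentially small error.
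\end{enumerate}
\end{theorem}

Randomness can be removed under the usual hardness assumptions, stated
precisely in Theorem~\ref{thm:prg}.

\begin{corollary}\label{cor:derand}
If\/ $\mathrm E$ requires circuits of exponential size, then FI belongs to
$\Tp$. If the same holds for circuits with SAT gates, then FI is $\Tp$-complete
under deterministic many-one reductions.
\end{corollary}

We do not prove deterministic completeness unconditionally.
Section~\ref{sec:random} gives an obstacle to each half of that statement.

The complexity of FI was taken up by Borchert, Ranjan, and Stephan~\cite{brs}.
The problem is coNP-hard and belongs to $\Sigma_2^p$, and they asked whether it
is $\Sigma_2^p$-complete. In 1996, Agrawal and Thierauf~\cite{at} used the
learning algorithm of Bshouty et al.~\cite{bshouty} to put the complement of FI
in $\mathrm{BP}\cdot\Sigma_2^p$. Completeness would therefore collapse the
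polynomial hierarchy to its third level. FI has since served as the counterpart
of Graph Isomorphism one level up in the hierarchy. We know of no later
improvement of the upper bound, not even membership in $\Pi_2^p$. A $\Tp$ bound
was known for conjunctions of constraints of bounded arity, where all implied
constraints can be listed~\cite{bhrv}. Without an oracle, FI can be solved in
time $2^{O(n)}$ times a polynomial (Luks~\cite{luks99}).

The upper bound uses nothing special about formulas or symmetric groups. Let a
finite group $G$ act on a set $\Omega$, both of exponential size, with all
operations computable in polynomial time (Def.~\ref{def:action}). The
\emph{Succinct String Isomorphism (SSI) problem} asks whether some element of
$G$ carries one given string $\Omega\to\{0,1\}$ to another, the strings being
given by circuits.

\begin{theorem}\label{thm:ssi}
For every efficient family of actions, SSI has a zero-error randomized
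polynomial-time algorithm that makes one round of parallel NP queries.
Alternatively, logarithmically many adaptive queries suffice.
\end{theorem}

\emph{Formula Automorphism} asks whether a nonidentity permutation of the
variables preserves the function computed by a formula. \emph{Negation
Equivalence} asks, given formulas $f$ and $g$, whether there is a vector $v$
such that $f(a)=g(a\oplus v)$ for all $a$.

\begin{corollary}\label{cor:equiv}
The following are equivalent under randomized many-one reductions: FI, its
complement, Formula Automorphism, Negation Equivalence, and any $\Tp$-complete
problem. Each of the following reduces to them in the same sense:
\begin{enumerate}[(i)]
\item equivalence of Boolean circuits under permutations of the variables, under
permutations with negations, and under invertible linear or affine
substitutions;
\item isomorphism of matroids given by matrices over $\mathbb Q$ or a finite
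field;
\item combinatorial equivalence of full-dimensional rational polytopes given by
their facet inequalities.
\end{enumerate}
\end{corollary}

For the relations in (i) see~\cite{brs}; for (ii) see Rao and Sarma~\cite{rao}.
A second argument gives upper bounds that involve no randomness.

\begin{theorem}\label{thm:s2}
For every efficient family of actions, SSI belongs to $\Stwo\cap\CeqP$. In
particular, FI belongs to $\Sigma_2^p\cap\Pi_2^p$.
\end{theorem}

\subsubsection{Philosophy: local to global}

Luks's method for explicit strings~\cite{luks82} examines the input through a
\emph{window}, a subset of the positions. A group element that respects the
string on the window is a \emph{local automorphism}. The central routine of
Babai's quasipolynomial algorithm~\cite{babai} enlarges a window, called the
``beard,'' in response to its current local automorphisms. Either a local
obstruction to symmetry appears, or the beard ceases to grow, and then the
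local automorphisms yield global ones.

We use a similar idea to eliminate a quantifier. The definition of isomorphism reads
``there is a group element that is correct at every position.'' On a window of
polynomial size, the inner quantifier can be checked directly. So we want a
small window on which every local automorphism is global. As in~\cite{babai},
we shall recognize such a window by the fact that it has stopped growing.

The existing algorithms cannot be applied as they stand. They read the whole
string, as does the faster recent algorithm of Hajiaghayi and
JafariRaviz~\cite{hj}. We share with~\cite{babai} the growing window and the
passage from local to global at the point where growth stops. The Unaffected
Stabilizer Theorem, which justifies that passage in~\cite{babai}, is not used
here.

\subsection{Strategy}

\subsubsection{Growing the beard}

Babai's windows are unions of orbits of the current group, so their local
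automorphisms form a subgroup. A single orbit is already too large for us. Our
local automorphisms will not form a group, and we need another reason why
growth stops early.

The obvious rule fails. Suppose that whenever a local automorphism $\sigma$
errs at a position $u$, we add $u$ to the window. Let $G=\F_2^n$ act on itself
by translation, and let the string be the indicator of $0$. The translation by
$u\ne0$ errs at $u$, and adding $u$ excludes no other translation. The process
can last $2^n-1$ steps.

Our rule keeps polynomially many small windows; the beard is their union. We
add $u$ to each of them. Then each window tosses a coin and, on heads, is
replaced by its image under $\sigma$. The Doubling Lemma
(Lemma~\ref{lem:doubling}) shows that the coin tosses of a window can be
recovered from the product of the group elements applied to it. This product
has only $|G|$ possible values. It follows that the process ends within
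$O(\log|G|)$ steps, even if the pairs $(\sigma,u)$ are chosen by an adversary
who knows all the coins in advance.

\subsubsection{Aggregating the queries}

Running the process step by step would take many rounds of queries. But
``the process can last $d$ steps'' is an NP statement, and $d$ is polynomially
bounded. Every run of the greatest possible length ends in a beard that cannot
grow. We can therefore ask about such beards without ever constructing one.

\subsection{The ingredients}

The new components are the growth rule and its analysis
(Section~\ref{sec:local}), and the resulting algorithm
(Section~\ref{sec:master}). They draw on several older ideas. Random
subproducts go back to Erd\H os and R\'enyi~\cite{er}, and doubling a cube of
subproducts is the device of the Babai--Szemer\'edi Reachability
Lemma~\cite{bs}. Small sets of positions that rule out wrong shifts of a pattern
appear in Vishkin's deterministic sampling~\cite{vishkin}. Maximizing a
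polynomially bounded quantity with parallel queries is a standard
technique~\cite{hem,busshay}.

The lower bound (Section~\ref{sec:lower}) is close to known results. It
combines the reduction of unique satisfiability to FI~\cite{brs}, closure of FI
under disjunction~\cite{at}, and randomized isolation~\cite{vv,ckr}. We give one
construction that covers all the problems we need.

The halving argument of Section~\ref{sec:obstruction} is familiar from the
theory of teaching sets (cf.~\cite{gk}). Counting small patterns to separate
orbits is a method of combinatorial reconstruction (cf.~\cite{ackr}).

\section{Preliminaries}

\subsection{Strings and windows}

Let the finite group $G$ act on $\Omega$ on the right, $u\mapsto u^\sigma$. A
\emph{string} is a map $\xx:\Omega\to\{0,1\}$. For $\tau\in G$ define $\xx^\tau$
by $\xx^\tau(u^\tau)=\xx(u)$. The \emph{orbit} of $\xx$ is
$\{\xx^\tau\mid\tau\in G\}$. For an arbitrary \emph{window}
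$W\subseteq\Omega$, put
\[
 \iso^W(\xx,\yy)=\{\rho\in G\mid \yy(u^\rho)=\xx(u)\text{ for all }u\in W\},
 \qquad \aut^W(\xx)=\iso^W(\xx,\xx).
\]
We omit the superscript when $W=\Omega$. The strings are \emph{isomorphic} if
$\iso(\xx,\yy)\neq\emptyset$.

If $\tau\in\iso(\xx,\yy)$, then $\yy(u^{\sigma\tau})=\xx(u^\sigma)$ for all $u$
and $\sigma$. Hence, for every window $W$,
\begin{equation}\label{eq:shift}
 \iso^W(\xx,\yy)=\aut^W(\xx)\,\tau .
\end{equation}

\begin{definition}[Efficient actions]\label{def:action}
A family of actions $(G_z,\Omega_z)$, indexed by binary words $z$, is
\emph{efficient} if the following hold.
\begin{enumerate}[(i)]
\item $G_z\subseteq\{0,1\}^m$ and $\Omega_z=\{0,1\}^\ell$, where $m,\ell\ge1$
can be computed in unary from $z$ in polynomial time.
\item Given $z$, one can test membership in $G_z$ and compute the identity,
products, inverses, and the action in polynomial time.
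\end{enumerate}
An instance of SSI consists of $z$ and circuits for two strings $\xx,\yy$ on
$\Omega_z$. The question is whether they are isomorphic.
\end{definition}

We drop the index $z$ and note that $|G|\le2^m$. FI is a special case of SSI
for the symmetric group acting on $\{0,1\}^n$ by permuting coordinates.

\subsection{Reductions and complexity classes}

Our randomized algorithms receive an error parameter $k$ in unary. A
\emph{zero-error} algorithm never gives a wrong answer, and reports failure with
probability at most $2^{-k}$. A \emph{randomized reduction} from $A$ to $B$ is a
randomized polynomial-time map that always sends nonmembers of $A$ to
nonmembers of $B$, and sends each member of $A$ into $B$ with probability at
least $1-2^{-k}$. Such reductions compose.

A language $A$ belongs to $\Stwo$~\cite{canetti,rs} if there is a
polynomial-time predicate $V$ such that, with $Y,Z$ of polynomial length,
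\[
 a\in A\ \Rightarrow\ (\exists Y)(\forall Z)\,V(a,Y,Z),\qquad
 a\notin A\ \Rightarrow\ (\exists Z)(\forall Y)\,\neg V(a,Y,Z).
\]
Clearly $\Stwo\subseteq\Sigma_2^p\cap\Pi_2^p$. A language belongs to $\CeqP$ if
it is the set on which two $\#\mathrm P$ functions agree.

We write $\#\alpha$ for the number of satisfying assignments of a formula
$\alpha$. Apart from the Cook--Levin theorem, we use two external results.
Neither is needed for Theorem~\ref{thm:ssi} or Theorem~\ref{thm:s2}.

\begin{theorem}[Valiant--Vazirani \cite{vv}]\label{thm:vv}
There is a randomized polynomial-time map $\alpha\mapsto\alpha'$ on formulas
with the following properties. If $\#\alpha=0$, then $\#\alpha'=0$. If $\alpha$
is satisfiable and has $p\ge1$ variables, then $\#\alpha'=1$ with probability
at least $1/(8p)$.
\end{theorem}

\begin{theorem}[Impagliazzo--Wigderson \cite{iw}, Klivans--van Melkebeek
\cite{kvm}]\label{thm:prg}
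Suppose that, for some $\epsilon>0$, a language in
$\mathrm E=\mathrm{DTIME}(2^{O(n)})$ requires circuits of size $2^{\epsilon n}$
for all large $n$. Then in time polynomial in $s$ one can compute a list of
$s$-bit words such that every circuit of size at most $s$ accepts a fraction of
the list within $1/s$ of its acceptance probability. The statement remains true
if SAT gates are allowed in both the hypothesis and the conclusion.
\end{theorem}

\section{Local certificates for succinct strings}\label{sec:local}

Fix a string $\xx$ throughout this section.

\subsection{The Doubling Lemma}

Let $L=((\sigma_1,u_1),\dots,(\sigma_d,u_d))$ be a sequence of elements of
$G\times\Omega$, and let $r$ be a binary vector of length at least $d$. Define
windows by
\begin{equation}\label{eq:windows}
 W_0(L,r)=\emptyset,\qquad
 W_i(L,r)=\bigl(W_{i-1}(L,r)\cup\{u_i\}\bigr)^{\sigma_i^{r_i}}
 \quad(1\le i\le d).
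\end{equation}
Here $\sigma_i^0$ is the identity and $\sigma_i^1=\sigma_i$. The window
$W_i(L,r)$ depends only on the first $i$ terms of $L$ and of $r$.

\begin{definition}[Support]\label{def:support}
The vector $r$ \emph{supports} $L$ if, for each $i=1,\dots,d$,
\begin{enumerate}[(a)]
\item $\xx(u_i^{\sigma_i})\ne\xx(u_i)$, and
\item $\xx(w^{\sigma_i})=\xx(w)$ for all $w\in W_{i-1}(L,r)$.
\end{enumerate}
\end{definition}

Thus $\sigma_i$ is a local automorphism of the current window, and $u_i$
witnesses that it is not global.

\begin{lemma}[Doubling Lemma]\label{lem:doubling}
A sequence $L$ of length $d$ is supported by at most $|G|$ vectors
$r\in\{0,1\}^d$.
\end{lemma}

\begin{proof}
Let $r$ support $L$. For $1\le i\le j\le d$, write
\[
 \gamma_{ij}(r)=\sigma_i^{r_i}\sigma_{i+1}^{r_{i+1}}\cdots\sigma_j^{r_j},
 \qquad w_{ij}=u_i^{\gamma_{ij}(r)}.
\]
By Eq.~\eqref{eq:windows}, $w_{ij}\in W_j(L,r)$. Condition (a) gives
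$\xx(w_{ii})=\xx(u_i)\oplus r_i$. For $j>i$, the point $w_{ij}$ is either
$w_{i,j-1}$ or its image under $\sigma_j$. Since $w_{i,j-1}\in W_{j-1}(L,r)$,
condition (b) gives $\xx(w_{ij})=\xx(w_{i,j-1})$. Consequently
\begin{equation}\label{eq:decode}
 \xx\bigl(u_i^{\gamma_{id}(r)}\bigr)=\xx(u_i)\oplus r_i
 \qquad(1\le i\le d).
\end{equation}

We claim that $r\mapsto\gamma_{1d}(r)$ is injective on the supporting vectors.
Suppose distinct supporting vectors $r,r'$ have the same image, and let $i$ be
the first coordinate in which they differ. Cancelling the common first $i-1$
factors yields $\gamma_{id}(r)=\gamma_{id}(r')$. Then $r_i=r_i'$ by
Eq.~\eqref{eq:decode}, a contradiction.
\end{proof}

\subsection{The beard stops growing}

Set $D=2m$. A \emph{seed} is a nonempty list $R$ of vectors in $\{0,1\}^D$.

\begin{definition}[Ladder, beard, height]
An \emph{$R$-ladder} for $\xx$ is a sequence $L$ of length $d\le D$ that is
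supported by every $r\in R$. Its \emph{beard} is the window
\[
 W(L)=\bigcup_{r\in R}W_d(L,r).
\]
The \emph{height} $h(\xx,R)$ is the greatest length of an $R$-ladder. The seed
is \emph{good} for $\xx$ if $h(\xx,R)<D$.
\end{definition}

The empty sequence is a ladder, and so is every initial segment of a ladder. A
beard has at most $D|R|$ points. Given $R$, $L$, and a circuit for $\xx$, we can
test whether $L$ is a ladder and compute its beard in polynomial time.

\begin{proposition}[Good seeds]\label{prop:seed}
Let $R$ consist of $t=2(m+\ell)+k$ independent uniform vectors. Then $R$ is good
for $\xx$ with probability at least $1-2^{-k}$.
\end{proposition}

\begin{proof}
Fix a sequence $L$ of length $D$. By the Doubling Lemma, a uniform vector
supports $L$ with probability at most $|G|/2^D\le2^{-m}$. So $L$ is an
$R$-ladder with probability at most $2^{-mt}$. There are at most
$2^{2m(m+\ell)}$ sequences of length $D$. The probability that any of them is an
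$R$-ladder is therefore at most $2^{-mk}$.
\end{proof}

\begin{theorem}[Local certificates]\label{thm:local}
Let $R$ be good for $\xx$, and let $L$ be any $R$-ladder of length $h(\xx,R)$.
Then
\begin{enumerate}[(a)]
\item $\aut^{W(L)}(\xx)=\aut(\xx)$;
\item $\iso^{W(L)}(\xx,\yy)=\iso(\xx,\yy)$ for every string $\yy$ isomorphic to
$\xx$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose $\sigma\in\aut^{W(L)}(\xx)\setminus\aut(\xx)$, and choose $u$ with
$\xx(u^\sigma)\ne\xx(u)$. Append $(\sigma,u)$ to $L$. The new sequence has length
at most $D$, because $R$ is good. Its last term satisfies both conditions of
Def.~\ref{def:support} for every $r\in R$. We have obtained a longer ladder, a
contradiction. This proves (a). Part (b) follows by applying
Eq.~\eqref{eq:shift} to the windows $W(L)$ and $\Omega$.
\end{proof}

The hypothesis in (b) is necessary: a string outside the orbit of $\xx$ may
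agree with $\xx$ on the beard. What matters is that a \emph{single} local
isomorphism that fails to be global now refutes isomorphism altogether.

\section{The Master Algorithm}\label{sec:master}

\subsection{Deciding isomorphism}

\noindent{\sf Procedure Succinct-Isomorphism}

\smallskip\noindent
Input: circuits for $\xx$ and $\yy$, a seed $R$\\
Output: ``isomorphic,'' ``not isomorphic,'' or ``fail''

\begin{enumerate}
\item For all $d=0,\dots,D$ in parallel, ask whether the following statements
hold.
\begin{itemize}
\item[$A_d$:] There is an $R$-ladder of length $d$ for $\xx$.
\item[$B_d$:] There are an $R$-ladder $L$ of length $d$ for $\xx$ and an element
$\rho\in\iso^{W(L)}(\xx,\yy)$.
\item[$C_d$:] There are $L$ and $\rho$ as in $B_d$, and a point $u\in\Omega$
with $\yy(u^\rho)\ne\xx(u)$.
\end{itemize}
\item $h\leftarrow\max\{d\mid A_d\text{ holds}\}$
\hfill(: $h=h(\xx,R)$ :)
\item {\bf if} $h=D$ {\bf then return} ``fail''
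\hfill(: the seed is not good :)
\item {\bf if} $B_h$ holds and $C_h$ does not {\bf then return} ``isomorphic''\\
{\bf else return} ``not isomorphic''
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:ssi} and Theorem~\ref{thm:main}(a)]
The witnesses $L,\rho,u$ have polynomial length and can be checked in
polynomial time, so all queries are NP queries. Choose $R$ as in
Prop.~\ref{prop:seed}. The procedure then fails with probability at most
$2^{-k}$. Assume it does not fail, so that $R$ is good.

Suppose the strings are isomorphic. Any isomorphism, together with any ladder
of length $h$, witnesses $B_h$. By Theorem~\ref{thm:local}(b), the element
$\rho$ in \emph{every} witness for $B_h$ is an isomorphism. Hence $C_h$ is
false, and the answer is ``isomorphic.''

Conversely, suppose $B_h$ is true and $C_h$ is false. Take a witness $(L,\rho)$
for $B_h$. No point $u$ completes it to a witness for $C_h$, so $\rho$ is an
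isomorphism.

For the adaptive version, note that $A_d$ implies $A_{d-1}$. Find $h$ by binary
search and then ask $B_h$ and $C_h$. This takes $\lceil\log_2(D+1)\rceil+2$
queries.
\end{proof}

\subsection{Automorphisms and canonical placement}

\begin{corollary}\label{cor:auto}
Formula Automorphism has a zero-error randomized polynomial-time algorithm with
one round of parallel NP queries. With adaptive NP queries, generators of the
automorphism group of a formula, and its order, can be found in zero-error
polynomial time.
\end{corollary}

\begin{proof}
Along with the $A_d$, ask for each $d$ whether there are a ladder $L$ of length
$d$ and a nonidentity element of $\aut^{W(L)}(\xx)$. Fail if $h=D$. Otherwise
the answer for $d=h$ decides the problem, by Theorem~\ref{thm:local}(a).

With adaptive queries, prefix search finds a ladder of length $h$. Its beard
gives a polynomial-time membership test for $\aut(\xx)$. For each $i\le j$, use
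the oracle to find an automorphism that fixes the variables $1,\dots,i-1$ and
takes $i$ to $j$, if one exists. These elements form transversals for the chain
of pointwise stabilizers. They generate the group, and its order is the product
of the sizes of the transversals.
\end{proof}

\begin{corollary}[Canonical placement]
Suppose $R$ is good for every string in the orbit of $\xx$. Given $R$ and a
circuit for $\xx$, one can find in deterministic polynomial time with an NP
oracle an element $\tau\in G$ such that the string $\xx^\tau$ depends only on
$R$ and the orbit of $\xx$.
\end{corollary}

\begin{proof}
Consider the pairs $(L,b)$ such that, for some $\zz$ in the orbit, $L$ is an
$R$-ladder for $\zz$ and $b$ is the restriction of $\zz$ to $W(L)$. This set
depends only on $R$ and the orbit. Membership is an NP statement, witnessed by
$\tau$ with $\zz=\xx^\tau$. Among the pairs with longest $L$, find the
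lexicographically first, and return a witness $\tau$ for it.

Suppose both $\zz$ and $\zz'$ give rise to this pair. Then $L$ is a longest
ladder for $\zz$, and the identity belongs to $\iso^{W(L)}(\zz,\zz')$. So
$\zz=\zz'$ by Theorem~\ref{thm:local}(b).
\end{proof}

There are only exponentially many circuits of a given size, and each orbit has
at most $2^m$ members. By Prop.~\ref{prop:seed}, one random seed of polynomial
length is very likely to serve all these orbits at once.

\section{The matching lower bound}\label{sec:lower}

Call a nonempty list of formulas \emph{positive} if at least one of them has
exactly one satisfying assignment.

\subsection{Reduction to unique solutions}

\begin{lemma}\label{lem:unique}
Every language in $\Tp$ has a randomized reduction to the set of positive lists.
\end{lemma}

\begin{proof}
On the given input, let the machine ask about the satisfiability of
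$\varphi_1,\dots,\varphi_q$. For $0\le j\le q$, the Cook--Levin theorem gives
formulas $\alpha_j,\beta_j$ with the following properties.
\begin{itemize}
\item $\alpha_j$ is satisfiable if and only if there is a set $J$ of $j$
satisfiable queries such that the machine accepts when exactly the queries in
$J$ are answered ``yes.''
\item $\beta_j$ is satisfiable if and only if at least $j+1$ queries are
satisfiable.
\end{itemize}
If $\beta_j$ is unsatisfiable, any such $J$ is the true set of satisfiable
queries. So the machine accepts if and only if, for some $j$, the formula
$\alpha_j$ is satisfiable and $\beta_j$ is not.

Let $p$ bound the number of variables of the $\alpha_j$. Apply
Theorem~\ref{thm:vv} to each $\alpha_j$ independently $8pk$ times. For each
result $\alpha'$, put on the list the formula
\[
 \psi(c,e,a,b)=
 \bigl(\neg c\wedge\neg e\wedge\alpha'(a)\wedge[b=0]\bigr)
 \vee\bigl(c\wedge[a=0]\wedge\beta_j(b)\bigr).
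\]
Here $a,b$ are disjoint vectors of variables and $c,e$ are two new variables. We
have $\#\psi=\#\alpha'+2\#\beta_j$. This equals $1$ exactly when $\#\alpha'=1$
and $\beta_j$ is unsatisfiable. If the machine rejects, the list is never
positive. If it accepts, the list is positive except with probability at most
$(1-1/(8p))^{8pk}\le2^{-k}$.
\end{proof}

\subsection{From unique solutions to isomorphism}

We identify a formula with its set of satisfying assignments. A \emph{period} of
$S\subseteq\F_2^N$ is a vector $v$ such that $S+v=S$.

\begin{lemma}\label{lem:translate}
From a list of formulas one can construct, in polynomial time, formulas for sets
$S,S^0,S^1\subseteq\F_2^N$, with $N$ odd, such that the following are equivalent:
\begin{enumerate}[(a)]
\item the list is positive;
\item $S$ has a nonzero period;
\item $S^1$ is a translate of $S^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
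Let the list be $\psi_1,\dots,\psi_K$. By repeating a formula and adding
variables that are forced to be $0$, arrange that $K$ is odd and that all the
formulas have the same even number $p$ of variables. Put $N=K(p+1)$ and
\[
 S_j=\{(0,a)\mid\psi_j(a)=1\}\cup\{(1,0)\}\subseteq\F_2\times\F_2^p,
 \qquad S=S_1\times\dots\times S_K.
\]
Call the first coordinate of each factor its \emph{flag}. Let $S^e$ consist of
the members of $S$ whose flags have sum $e\in\F_2$. Since parity has formulas of
quadratic size, all three sets have small formulas.

A period of $S_j$ with flag $0$ must fix $(1,0)$, so it is zero. A vector $(1,b)$
is a period of $S_j$ exactly when $b$ is the only solution of $\psi_j$. The $S_j$
are nonempty, so the periods of $S$ are the tuples of periods of the $S_j$. This
proves that (a) and (b) are equivalent.

If $b$ is the only solution of $\psi_j$, translation by $(1,b)$ in the $j$-th
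factor alone interchanges $S^0$ and $S^1$. So (a) implies (c). Finally, let
$S^0+v=S^1$. Then also $S^1+v=S^0$, so $v$ is a period of $S$. It is nonzero
because $S^0$ and $S^1$ are disjoint and not both empty. So (c) implies (b).
\end{proof}

Next we encode translations as permutations. Take $2N$ variables $x_{i,e}$, where
$1\le i\le N$ and $e\in\F_2$. Identify an assignment with its set of true
variables. Define
\[
 \widehat a=\{x_{i,a_i}\mid1\le i\le N\}\quad(a\in\F_2^N),\qquad
 P_i=\{x_{j,e}\mid j\le i,\ e\in\F_2\}.
\]
For $S\subseteq\F_2^N$, let
$\widehat S=\{\widehat a\mid a\in S\}\cup\{P_1,\dots,P_N\}$. A formula for $S$
gives a formula for $\widehat S$ in polynomial time. For $v\in\F_2^N$, let
$\pi_v$ be the permutation $x_{i,e}\mapsto x_{i,e+v_i}$.

\begin{lemma}\label{lem:permute}
Let $N$ be odd and $S,T\subseteq\F_2^N$. The isomorphisms from $\widehat S$ to
$\widehat T$ are exactly the permutations $\pi_v$ with $S+v=T$.
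\end{lemma}

\begin{proof}
Each $\widehat a$ has odd size, so $P_i$ is the only member of size $2i$ in
either family. An isomorphism therefore fixes every $P_i$, and hence every pair
$\{x_{i,0},x_{i,1}\}$. So it is one of the $\pi_v$. The permutation $\pi_v$ fixes
the $P_i$ and takes $\widehat a$ to $\widehat{a+v}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and Cor.~\ref{cor:equiv}]
Apply Lemmas~\ref{lem:unique} and~\ref{lem:translate}. The pair $(S^0,S^1)$ gives
a reduction to Negation Equivalence. By Lemma~\ref{lem:permute}, the pair
$(\widehat{S^0},\widehat{S^1})$ gives a reduction to FI, and $\widehat S$ gives a
reduction to Formula Automorphism. Since $\Tp$ is closed under complementation,
it remains to treat the complement of FI, for which the error must lie on the
other side.

Let $A\in\Tp$, with a machine asking $\varphi_1,\dots,\varphi_q$, and let
$\alpha_j,\beta_j$ be as in the proof of Lemma~\ref{lem:unique}. The construction
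above, applied to the complement of $A$, gives a reduction from $A$ to the
complement of FI that never errs on members of $A$ and errs on nonmembers with
probability at most $2^{-k}$. For this one direction, the equivalence in
Cor.~\ref{cor:equiv} is understood with the error on that side.

For the converse reductions, suppose a problem has a zero-error algorithm with
one round of NP queries. The pairs (input, seed) on which it answers ``yes''
form a language in $\Tp$, and attaching a random seed is a randomized reduction
to that language. The same holds for the answer ``no.'' By Theorem~\ref{thm:ssi}
and Cor.~\ref{cor:auto}, this covers FI, its complement, Formula Automorphism,
Negation Equivalence, and item (i).

Items (ii) and (iii) are instances of SSI for a symmetric group acting on
subsets. For a matroid, the string records whether a set of columns is
independent. For a polytope, it records whether a set of facets has a common
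point. The maximal such sets give the vertex--facet incidences, which determine
the face lattice. Both strings can be evaluated in polynomial time, by Gaussian
elimination and linear programming, respectively.
\end{proof}

\section{Local obstructions}\label{sec:obstruction}

\subsection{Every non-isomorphism has a small obstruction}

\begin{lemma}\label{lem:obstruction}
If $\xx$ and $\yy$ are not isomorphic, there is a window $T$ with
$|T|\le1+\log_2|G|$ such that $\iso^T(\xx,\yy)$ or $\iso^T(\yy,\xx)$ is empty.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the union of the two orbits, so $|\mathcal C|\le2|G|$. While
more than one string remains, choose a position where the remaining strings do
not all agree, and keep those with the less frequent value there, breaking ties
arbitrarily. Each step keeps at least one string and at most half of them. We
end with a string $\zz$ and a set $T$ of at most $\log_2|\mathcal C|$ positions
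such that no other member of $\mathcal C$ agrees with $\zz$ on $T$.

The family $\mathcal C$ is $G$-invariant. Applying an element of $G$ to $\zz$ and
$T$, we may assume $\zz\in\{\xx,\yy\}$, say $\zz=\xx$. If
$\rho\in\iso^T(\xx,\yy)$, then $\yy^{\rho^{-1}}$ agrees with $\xx$ on $T$ and so
equals $\xx$. This is impossible.
\end{proof}

\subsection{Symmetric alternation and exact counting}

\begin{proof}[Proof of Theorem~\ref{thm:s2}]
For $\Stwo$, let $Y$ name a group element $\rho$, and let $Z$ list $m+1$ points,
forming a window $T$. The predicate accepts if
\[
 \rho\in G,\qquad\rho\in\iso^T(\xx,\yy),\qquad\rho^{-1}\in\iso^T(\yy,\xx).
\]
An isomorphism is accepted against every $Z$. If there is no isomorphism, a list
containing the window of Lemma~\ref{lem:obstruction} defeats every $Y$.

For $\CeqP$, given $\vec u\in\Omega^{m+1}$ and $\vec b\in\{0,1\}^{m+1}$, put
\[
 c_{\xx}(\vec u,\vec b)=
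 \bigl|\{\rho\in G\mid\xx(u_i^\rho)=b_i\text{ for all }i\}\bigr|.
\]
Isomorphic strings have the same vector of counts. For nonisomorphic strings,
assume by symmetry that Lemma~\ref{lem:obstruction} gives
$\iso^T(\xx,\yy)=\emptyset$. Let $\vec u$ include all points of $T$, and let
$b_i=\xx(u_i)$. Then $c_{\xx}(\vec u,\vec b)\ge1$ and $c_{\yy}(\vec u,\vec b)=0$.
So the strings are isomorphic if and only if $\|c_{\xx}-c_{\yy}\|^2=0$, that is,
\[
 \langle c_{\xx},c_{\xx}\rangle+\langle c_{\yy},c_{\yy}\rangle
 =2\langle c_{\xx},c_{\yy}\rangle .
\]
The inner product $\langle c_{\xx},c_{\yy}\rangle$ counts the triples
$(\vec u,\rho,\rho')$ with $\xx(u_i^\rho)=\yy(u_i^{\rho'})$ for all $i$. Both
sides are therefore $\#\mathrm P$ functions.
\end{proof}

\section{Concluding remarks}

\subsection{Dependence on randomness}\label{sec:random}

The Master Algorithm asks little of its seed.

\begin{proof}[Proof of Cor.~\ref{cor:derand}]
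For each sequence $L$ of length $D$, a polynomial-size circuit with no oracle
gates recognizes the vectors that do not support $L$. By the Doubling Lemma, it
accepts at least half of $\{0,1\}^D$. Take the list of Theorem~\ref{thm:prg} for
a sufficiently large polynomial $s$, and truncate its words to $D$ bits. Each of
these circuits accepts a member of the list, so the list is a good seed. The
Master Algorithm now places FI in $\Tp$.

A polynomial-size circuit with SAT gates can test whether given random bits make
the map of Theorem~\ref{thm:vv} produce a formula with exactly one solution.
Under the stronger hypothesis, take $s$ larger than $8p$ and than the size of
this circuit. Running the map on every word of the list derandomizes
Lemma~\ref{lem:unique}. The remaining reductions are deterministic.
\end{proof}

No black-box argument removes randomness from the upper bound, even if adaptive
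queries are allowed. Model an NP query as a DNF in the entries of the two truth
tables. Its \emph{width} is the largest number of entries read by a witness.

\begin{proposition}
Let $N$ be odd. A deterministic algorithm that decides isomorphism of Boolean
functions of $2N$ variables with $q$ adaptive DNF queries of width at most $w$
must have $qw\ge2^{N/2}$.
\end{proposition}

\begin{proof}
Restrict the input to pairs $\widehat S,\widehat T$. By Lemma~\ref{lem:permute},
the algorithm decides whether $T$ is a translate of $S$. Maintain a partial
assignment to the membership bits of $S$ and $T$. If a query has a satisfiable
term consistent with this assignment, fix the bits of that term and answer
``yes.'' Otherwise answer ``no.'' Every completion agrees with all the answers.

At the end, $S$ is fixed on a set $X$ and $T$ on a set $Y$, with $|X|+|Y|\le qw$.
If $qw<2^{N/2}$, there is a vector $v\notin X+Y$. Then $X+v$ and $Y$ are disjoint,
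so some completion satisfies $T=S+v$. Changing $S$ at one point outside $X$
gives a completion with $|S|\ne|T|$. The algorithm is wrong on one of the two.
\end{proof}

There is an obstacle on the other side as well. By Theorem~\ref{thm:s2}, a
deterministic many-one reduction even from SAT to FI would imply
$\NP\subseteq\CeqP$. This inclusion fails relative to an oracle
(Tor\'an~\cite{toran}).

\subsection{How hard is Formula Isomorphism?}

Theorem~\ref{thm:s2} sharpens the answer of Agrawal and Thierauf: if FI is
$\Sigma_2^p$-complete, the polynomial hierarchy collapses to $\Stwo$.
Corollary~\ref{cor:equiv} shows that the difficulty does not come from the
group. For explicit strings, Luks's algorithm handles $2$-groups in polynomial
time, while large alternating groups require the machinery of~\cite{babai}. For
succinct strings, translations of $\F_2^n$ are already as hard as any efficient
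action, up to randomized reductions.

\subsection{Outlook}

We leave two questions. Are isomorphism of represented matroids and
combinatorial equivalence of polytopes also $\Tp$-hard under randomized
reductions? Can the reductions from affine equivalence to FI, and from FI to
Formula Automorphism, be made deterministic without a hardness assumption?

\end{document}
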